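\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb,mathrsfs,stmaryrd,fullpage}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Thmintro}{Theorem}
\renewcommand{\theThmintro}{\Alph{Thmintro}}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\KZ}{\mathrm{KZ}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fps}{\llbracket h\rrbracket}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\sE}{\mathscr E}
\newcommand{\sK}{\mathscr K}
\newcommand{\sR}{\mathscr R}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\un}{\mathbf 1}

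\begin{document}

\title[Quantizations of symmetric spaces at real $q$]{Quantizations of symmetric spaces at real $q$: cyclotomic Knizhnik--Zamolodchikov equations, Letzter--Kolb coideals and Vogan diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
De Commer, Neshveyev, Tuset and Yamashita attached three ribbon twist-braided module C$^*$-categories to a compact symmetric pair and a number $0<q<1$, and conjectured that they are equivalent. They proved this in rank one, and later compared two of the three constructions over formal power series. We prove the equivalence of all three for every $0<q<1$. The correspondence is explicit: we determine in all Hermitian types the parameter of the cyclotomic KZ-equations that matches a given coideal, and we compute the lowest weights of the corresponding modules over the twisted Drinfeld double.
\end{abstract}

\maketitle
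\tableofcontents

\section*{Introduction}

The representation category of a compact simply connected simple Lie group $U$ can be deformed either by passing to the algebra $U_q(\mf g)$, or by changing the associator with the help of the Knizhnik--Zamolodchikov (KZ) equations. Drinfeld \cite{Dr} showed that the results are equivalent when $q=e^h$ is a formal power series. For numerical $q$ this is a theorem of Kazhdan and Lusztig \cite{KL}, proved by quite different means; see \cite{NT} for the unitary version.

Given an involution $\sigma$ of $U$, one can ask the same question about the representations of $U^\sigma$, viewed as a module category. De Commer, Neshveyev, Tuset and Yamashita \cite{DNTY19} singled out three candidates for its deformation:
\begin{itemize}
\item representations of $\mf u^\sigma$, with the associator given by the cyclotomic KZ-equations of Enriquez and Etingof \cite{EE,En};
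\item representations of a Letzter--Kolb coideal of $U_q(\mf g)$ \cite{Le99,Ko14}, with the universal $K$-matrix of Bao--Wang and Balagovi\'c--Kolb \cite{BW,BK,Ko20};
\item unitary modules, in general infinite dimensional, over a Drinfeld double twisted by a Vogan form of $\sigma$.
\end{itemize}
They conjectured that for $0<q<1$ these lead to equivalent ribbon twist-braided module C$^*$-categories \cite[Conjecture~4.1]{DNTY19}, and confirmed this for $\mf{su}_2$. In \cite{DNTY23} they proved that the first two constructions agree for formal $h$, by a cohomological method going back to Drinfeld and to Brochier \cite{Br}. In the Hermitian case both sides depend on a parameter. The KZ-parameter $s+\mu\in\R\oplus h\R\fps$ matching a given coideal was found there in type AIII, while in the other types only $s$ was computed. A general formula for $\mu$, the case of numerical $q$, and the comparison with the third construction were left as problems.

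We know of the following further results for numerical $q$. In the non-Hermitian case, the type B braid group representations on tensor products of $\mf g$-modules are compared in \cite[Corollary~5.15]{DNTY23}. Hoshino \cite{Ho} classified, in type A, the module categories with the fusion rules of a Levi subgroup. De Commer and Matassa \cite{DCM} realized the $K$-matrix as a character of a subalgebra of the twisted double. De Commer \cite{DC} studied the unitary modules attached to this character and asked for their extremal weights.

In this paper we solve the three problems above. The notation is recalled in Section~\ref{sec:prelim}.

\begin{Thmintro}\label{thm:A}
Let $\mf u^\theta<\mf u$ be an irreducible Hermitian symmetric pair with distinguished root $\alpha_o$. For every formal Letzter--Kolb $*$-coideal $U_h^{\mathbf t}(\mf g^\theta)$, $\mathbf t\in\mc T^*$, the parameter of \cite[Theorem~5.8]{DNTY23} is
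\[
s+\mu=\frac2\pi\operatorname{arsinh}\Bigl(\frac{q_o^{1/2}(1+q_o)}{2\ii}\,s_o\Bigr)\quad\text{\rm(S-type)},\qquad
s+\mu=\frac2\pi\log\bigl(q^{(\alpha_o^-,\alpha_o^-)}c_o\bigr)\quad\text{\rm(C-type)}.
\]
\end{Thmintro}

We denote the right hand side by $x$ and use it to label the coideals, with $x=0$ in the non-Hermitian case. For real $h$ and $x$ the first two constructions give categories $\mc C_\KZ(\sigma,x)$ and $\mc C_q(\theta,x)$. The classical limit of the coideal is the fixed point algebra of a conjugate $\sigma_x$ of $\theta$.

\begin{Thmintro}\label{thm:B}
For all $q=e^h>0$, $q\ne1$, and all values of $x$, the ribbon twist-braided module C$^*$-categories $\mc C_\KZ(\sigma_x,x)$ and $\mc C_q(\theta,x)$ are equivalent, over a unitary braided equivalence between the Drinfeld category and the category of admissible $U_q(\mf g)$-modules.
\end{Thmintro}

Next, let $\nu$ be any nontrivial involution preserving the maximal torus and the positive roots, and put $K=U^\nu$. For an irreducible representation $Y$ of $K$ with lowest weight $\lambda_Y$, let
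\[
\Lambda_Y=\lambda_Y-\rho_K+\omega_x .
\]
Here $\rho_K$ is the half-sum of the positive roots of $K$, and $\omega_x$ is defined by $2h(\omega_x,\gamma)=\pi\ii x\gamma(Z)$, where $Z$ is the normalized central element of $\mf u^\nu$ (zero in the non-Hermitian case).

\begin{Thmintro}\label{thm:C}
Let $0<q<1$. The irreducible lowest weight modules $M(\rho+\Lambda_Y)$ associated with $\nu$ as in Section~\ref{ssec:double} are unitarizable. The assignment $Y\mapsto M(\rho+\Lambda_Y)$ extends to an equivalence of ribbon twist-braided module C$^*$-categories between $\mc C_\KZ(\nu,x)$ and the category generated by $M(\rho-\rho_K+\omega_x)$.
\end{Thmintro}

Our starting point is the formal theorem of \cite{DNTY23}. To prove Theorem~\ref{thm:A} we note that replacing the base object of the module category by another one-dimensional object shifts the parameter on both sides by a multiple of $h$. This gives infinitely many values at which the traces of the $K$-matrices can be compared, and these values determine the traces.

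Theorem~\ref{thm:B} does not require the formal twist to converge. In the unitary setting the twists form a \emph{compact} group. Its orbits are therefore separated by invariant polynomials, each depending on finitely many matrix blocks, and such polynomials can be continued analytically in $h$. This extends the use of characters in \cite[Corollary~5.15]{DNTY23}; compactness of the set of unitary twists was used in \cite{NT} to pass to limits in $q$. The Kazhdan--Lusztig theorem is not needed, and for $q>0$ it comes out of the argument.

For Theorem~\ref{thm:C} we show that the $K$-matrix generates all intertwiners of the coideal. It follows that suitable representations of the quantized function algebra of $U/K$ define module functors into modules over the twisted double. The eigenvalues of the braid, known from Theorem~\ref{thm:B}, then determine the lowest weights and force these functors to be full.

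Section~\ref{sec:prelim} collects the results we quote. Sections~\ref{sec:par}, \ref{sec:real} and~\ref{sec:vogan} contain the proofs of the three theorems. We take $\mf u$ simple throughout and comment on the semisimple case in Remark~\ref{rem:ss}.

Two questions are not addressed here. We do not classify all unitary lowest weight modules over the twisted double, and we say nothing about general coadjoint orbits, which form the remaining problem raised in \cite{DNTY23}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
We follow the notation of \cite{DNTY23}, writing $\ii=\sqrt{-1}$. Thus $\mf u$ is a compact simple Lie algebra, $\mf g=\mf u^\C$, and $U\subset G$ are the simply connected groups. We fix a maximal torus $T$, with $\mf h=\mf t^\C$, Weyl group $W$, lattices $P\supset Q$, simple roots $\alpha_i$ and fundamental weights $\varpi_i$ ($i\in I$), and $\rho=\sum_i\varpi_i$. The value of $\omega\in P$ at $t\in T$ is written $t^\omega$. Short roots have square length $2$, and $q_i=q^{(\alpha_i,\alpha_i)/2}$. In $U_q(\mf g)$ we have
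\[
\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\qquad \Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i,\qquad E_i^*=F_iK_i .
\]
The $R$-matrix is $\sR=\tilde\sR\,q^{-(\mathrm{wt},\mathrm{wt})}$, where $\tilde\sR=1+\sum_i(q_i^{-1}-q_i)E_i\otimes F_i+\cdots$. It satisfies $\sR^*=\sR_{21}$.

For $\varpi\in P_+$ we let $V(-\varpi)$ be the irreducible module, classical or quantum, of \emph{lowest} weight $-\varpi$, and $\eta_\varpi$ a unit lowest weight vector. The central element $C$ acts on it by $(\varpi,\varpi+2\rho)$. The right categorical trace is $\Tr_q=\Tr(K_{-2\rho}\,\cdot)$.

Let $\tau$ be a diagram automorphism with $\tau^2=\id$, and put $\sR^\tau=(\id\otimes\tau)(\sR)$. If $\tau\varpi=\varpi$, we let $\tau$ act on $V(-\varpi)$ so that it fixes $\eta_\varpi$. A \emph{ribbon $\tau$-braid} for a coaction $\alpha$ of $U_q(\mf g)$ is an invertible element $\mc E$ such that
\[
\mc E\,(\id\otimes\tau)\alpha(\cdot)=\alpha(\cdot)\,\mc E,\qquad
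(\alpha\otimes\id)(\mc E)=\sR_{21}\mc E_{02}\sR^\tau_{12},\qquad
(\id\otimes\Delta)(\mc E)=\sR_{21}\mc E_{02}\sR_{12}^\tau\mc E_{01}.
\]
See \cite[Section~1.4]{DNTY23} for the version with associators $\Phi$ and $\Psi$. Multiplying a twist-braid by a group-like element does not change the equivalence class of the module category \cite[Section~1]{DNTY19}, so we only use braids twisted by diagram automorphisms.

For a closed subgroup $K<U$, we denote by $\mc U(G^n)$ and $\mc U(K\times G^n)$ the direct products of the endomorphism algebras of the irreducible representations of $U^n$ and $K\times U^n$. \emph{Twisting} by counital elements $\mc F\in\mc U(G^2)$ and $\mc G\in\mc U(K\times G)$ conjugates the coproduct by $\mc F$ and the coaction by $\mc G$, and acts on the remaining data by
\begin{equation}\label{eq:twist}
\begin{aligned}
\Phi&\mapsto\mc F_{2,3}\mc F_{1,23}\Phi\mc F_{12,3}^{-1}\mc F_{1,2}^{-1},&\qquad
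\mc R&\mapsto\mc F_{21}\mc R\mc F^{-1},\\
\Psi&\mapsto\mc F_{1,2}\mc G_{0,12}\Psi\mc G_{01,2}^{-1}\mc G_{0,1}^{-1},&
\mc E&\mapsto\mc G\mc E(\id\otimes\tau)(\mc G)^{-1}.
\end{aligned}
\end{equation}
If $\mc F$ and $\mc G$ are unitary and $\mc F$ is $\tau$-invariant, this is an equivalence of ribbon $\tau$-braided module C$^*$-categories.

\subsection{Cyclotomic KZ-equations}
Let $\sigma=(\Ad k)\circ\tau$, $k\in U$, be a nontrivial involution, $K=U^\sigma$, and $\mf u=\mf k\oplus\mf m$ the eigenspace decomposition. In the Hermitian case $\tau=\id$, and we fix $Z\in\mf z(\mf k)$ with $(\operatorname{ad}Z)^2=-1$ on $\mf m$. Otherwise we put $Z=0$. With $\hbar=h/\pi\ii$, let $\Psi_{\KZ,y}$ be the normalized monodromy from $0$ to $1$ of
\[
H'(w)=\Bigl(\frac{\hbar(t^{\mf k}_{12}-t^{\mf m}_{12})}{w+1}+\frac{\hbar t^{\mf u}_{12}}{w-1}+\frac{\hbar(2t^{\mf k}_{01}+C^{\mf k}_1)+yZ_1}{w}\Bigr)H(w),
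\]
where $t^{\mf u}=t^{\mf k}+t^{\mf m}$ is the invariant tensor and $C^{\mf k}$ is the Casimir element. Put
\begin{equation}\label{eq:EKZ}
\mc E_{\KZ,y}=\exp\bigl(-h(2t^{\mf k}_{01}+C_1^{\mf k})-\pi\ii yZ_1\bigr)k_1 .
\end{equation}
The \emph{KZ-data} are $(\Phi_\KZ,e^{-ht^{\mf u}},\Psi_{\KZ,y},\mc E_{\KZ,y})$, with undeformed coproduct and coaction. They make sense for formal $h$ and $y=s+\mu\in\R\fps$.

For real $h$ and $y$ the residues are skew-adjoint, hence nonresonant. The KZ-data are then real analytic in $h$ in every block, and their Taylor series at $h=0$ are the formal data. They turn the representation category of $K$ into a ribbon $\tau$-braided module C$^*$-category $\mc C_\KZ(\sigma,y)$. In the language of \cite{DNTY19}, the term $yZ_1$ amounts to tensoring with a unitary character of $\mf k$. Conjugating $(k\tau,Z)$ by an element of $U$ gives an equivalent category.

\subsection{Letzter--Kolb coideals}\label{ssec:coideal}
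The facts in this subsection are taken from \cite[Sections~3.2 and~4]{DNTY23}. Let $\theta$ be a nontrivial involution in Satake form, with black vertices $X\subset I$, acting on weights by $\Theta=-w_X\tau_\theta$. Its outer class is $\tau=\tau_\theta\tau_0$, where $\tau_0=-w_0$; these diagram automorphisms preserve $X$. Let $I_{\mathrm{ns}}$ be the set of $i$ with $\Theta\alpha_i=-\alpha_i$, and $I_{\mc S}$ the set of $i\in I_{\mathrm{ns}}$ such that $(\alpha_j^\vee,\alpha_i)$ is even for all $j\in I_{\mathrm{ns}}$. A Hermitian pair is either of S-type, with $I_{\mc S}=\{o\}$, or of C-type, with $I_{\mc S}=\emptyset$ and two distinguished vertices $o$, $o'=\tau_\theta(o)$.

The coideal $B^x$ is generated by $U_q(\mf h^\theta)$, $U_q(\mf g_X)$ and
\[
B_i=F_i-c_iz_{\tau_\theta(i)}T_{w_X}(E_{\tau_\theta(i)})K_i^{-1}+s_i\kappa_i\frac{K_i^{-1}-1}{q_i^{-1}-1}\qquad(i\notin X).
\]
Here $z_i=\kappa_i^2$ are unimodular constants determined by $\theta$, and $z_i/z_{\tau_\theta(i)}=\pm1$. With $\alpha_i^-=\frac12(\alpha_i-\Theta\alpha_i)$, we take $c_i=q^{-(\alpha_i^-,\alpha_i^-)}$ and $s_i=0$, except that
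\[
s_o=\frac{2\ii\sinh(\pi x/2)}{q_o^{1/2}(1+q_o)}\quad\text{(S-type)},\qquad
c_o=e^{\pi x/2}q^{-(\alpha_o^-,\alpha_o^-)},\quad c_{o'}=e^{-\pi x/2}q^{-(\alpha_o^-,\alpha_o^-)}\quad\text{(C-type)}.
\]
In the non-Hermitian case only $x=0$ is allowed. For formal $h$ we take $x\in\R\fps$ and complete $h$-adically; this gives exactly the parameter set $\mc T^*$ of \cite{DNTY23}. For real $h\neq0$ and $x\in\R$ we get the $*$-coideals of \cite{DNTY19}. We then let $\mc C_q(\theta,x)$ be the category of $B^x$-submodules of admissible finite dimensional $*$-representations of $U_q(\mf g)$.

At $h=0$ the above elements generate $\mf g^{\sigma_x}$ for a $U$-conjugate $\sigma_x$ of $\theta$, with $\sigma_0=\theta$. Put $K_x=U^{\sigma_x}$. In the Hermitian case we fix the sign of the central element $Z_x$ by requiring $\kappa_o(Z_x,X_{\alpha_o})>0$ in S-type, and by requiring $-\ii(\alpha_o-\alpha_{o'})$ to be positive on the $\mf h$-component of $Z_x$ in C-type. By \cite[Section~4.3]{DNTY23}, $Z_x$ is obtained from $\ii\varpi_o^\vee$ by conjugation with an element of $U$ that centralizes $\mf h^\theta$ and depends continuously on the constant term $x^{(0)}$. In S-type $\varpi_o^\vee$ is orthogonal to $\mf h^\theta$ \cite[Corollary~3.6]{DNTY23}.

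The $K$-matrix of $B^0$ has the form
\begin{equation}\label{eq:K}
\sK^0=\mf X\,\xi\,T_{w_X}^{-1}T_{w_0}^{-1},
\end{equation}
where $\xi$ is an invertible function of the weight and $\mf X$ is $1$ plus terms of positive weight. When the second leg of $\sE^0=\sR_{21}(1\otimes\sK^0)\sR^\tau$ is evaluated in a representation, the matrix entries lie in the uncompleted algebra $B^0$ \cite{Ko20}. In the Hermitian case this algebra has characters $\chi_x$ which agree with the counit on the generators, except that
\begin{equation}\label{eq:chi}
\chi_x(B_o)=\ii\kappa_oq_o^{-1/2}\,\frac{2\sinh(\pi x/2)}{q_o^{-1}-q_o}\quad\text{(S-type)},\qquad
\chi_x(K_\omega)=e^{-\pi x\omega(\varpi_o^\vee)/2}\quad\text{(C-type)}.
\end{equation}
The $K$-matrix and the ribbon braid of $B^x$ are $\sK^x=(\chi_x\otimes\id)(\sE^0)$ and $\sE^x=\sR_{21}(1\otimes\sK^x)\sR^\tau$.

We will use the following computation of Koornwinder \cite{Koo}. Put $[a]=(q^a-q^{-a})/(q-q^{-1})$.

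\begin{Lem}\label{lem:sl2}
For $a\in\R$, let $b_a=F-q^{-2}\kappa^2EK^{-1}+\ii\kappa q^{-1/2}[a]K^{-1}\in U_q(\mf{sl}_2)$. Its eigenvalues in the irreducible module of dimension $m+1$ have the form $\ii\kappa q^{-1/2}[a+j]$ with $j\in m+2\Z$.
\end{Lem}

\begin{proof}
For $m=1$ compute the trace and determinant. For tensor powers of the two-dimensional module use induction and $\Delta(b_a)=b_a\otimes K^{-1}+1\otimes b_0$.
\end{proof}

\subsection{The formal comparison theorem}
The next statement combines Proposition~4.22, Lemma~5.3, Theorems~5.4, 5.5, 5.8, 5.10 and Remark~5.9 of \cite{DNTY23}.

\begin{Thm}\label{thm:formal}
Let $h$ be formal. Let $\pi\colon U_h(\mf g)\to\mc U(G)\fps$ be a $*$-homomorphism that is the standard one modulo $h$, and let $u\in1+h\mc U(G)\fps$ be a unitary such that $\pi^B=(\Ad u)\pi$ maps $B^x$ onto a dense subalgebra of $\mc U(K_x)\fps$. Such $\pi$ and $u$ exist. For any choice of them there are $y(x)\in\R\fps$, $k_x\in U$ with $\sigma_x=(\Ad k_x)\circ\tau$, and unitary power series $\mc F$, $\mc G$, $v$ with constant term $1$ such that:
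\begin{enumerate}
\item twisting the KZ-data by $(\mc F,\mc G)$ gives trivial associators, together with the coproduct, $R$-matrix and coaction transported by $\pi$ and $\pi^B$;
\item $\pi\circ\tau=(\Ad v)\circ\tau\circ\pi$, $\ v\tau(v)=1$, and $\mc F=(v\otimes v)(\tau\otimes\tau)(\mc F)\Delta(v)^{-1}$;
\item $(\pi^B\otimes\pi)(\sE^x)=\mc G\,\mc E_{\KZ,y(x)}(\id\otimes\tau)(\mc G)^{-1}(1\otimes v^{-1})$.
\end{enumerate}
In the Hermitian case $v=1$, $y(x)$ is unique, $y(x)^{(0)}=x^{(0)}$, and any two ribbon braids for this coaction differ by a factor in $1\otimes Z(U)$.
\end{Thm}

We also need Letzter's theorem on spherical vectors \cite{Le00}, in the form of \cite[Appendix~B]{DNTY23}. The module $V(-\lambda)$ has a nonzero $K_x$-invariant vector if and only if
\begin{equation}\label{eq:sph}
\lambda|_{\mf h^\theta}=0\qquad\text{and}\qquad(\lambda,\alpha_i^\vee)\in2\Z\quad\text{for all }i\in I_{\mathrm{ns}}.
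\end{equation}
This vector is then unique up to a scalar, and it lifts to a $B^x$-invariant vector in $V(-\lambda)\fps$.

\section{The parameter in the Hermitian case}\label{sec:par}

In this section $h$ is formal and $\theta$ is Hermitian. Theorem~\ref{thm:A} says that $y(x)=x$. We write $K$, $Z$, $k$, $y_0$ for $K_0$, $Z_0$, $k_0$, $y(0)$.

\subsection{Characters and a symmetry}
Fix a nontrivial character $\psi$ of $K$. For $n\in\Z$, let $\psi_n=\psi^n\circ\pi^B\colon B^0\to\C\fps$. Integrable characters of coideals are studied in detail in \cite{Me}. We need only the following.

\begin{Lem}\label{lem:char}
There is $b\in\R\setminus\{0\}$ such that $\psi_n=\chi_{nbh}$ for all $n\in\Z$.
\end{Lem}

\begin{proof}
The character $\psi_n$ occurs in some module $V\fps$. By density of $\pi^B(B^0)$, a character occurring in such a module is determined by its reduction modulo $h$. It equals the counit on $U_h(\mf g_X)$. Since the eigenvalues of $H\in\mf h^\theta$ are independent of $h$, we have $\psi_n(H)=n\,d\psi(H)$. As $d\psi$ is proportional to $(Z,\cdot)$, this is $n$ times a fixed real multiple of $(\varpi_o^\vee,H)$.

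Let $i\notin X\cup I_{\mc S}$. There is $e\in T\cap K$ with $e^{\alpha_i}\ne1$. Indeed, if $i\notin I_{\mathrm{ns}}$ we can find it in $\exp(\mf t^\theta)$, and otherwise we take $e=\exp(\pi\ii H_j)$ for some $j\in I_{\mathrm{ns}}$ with $(\alpha_j^\vee,\alpha_i)$ odd. The automorphism $\Ad e$ preserves $B^0$ and multiplies $B_i$ by $e^{-\alpha_i}$. The character $\psi_n\circ\Ad e$ occurs in $V\fps$ and has the same reduction as $\psi_n$, so the two coincide. Hence $\psi_n(B_i)=0$.

In C-type the lemma now follows from \eqref{eq:chi}. In S-type $\psi_n$ vanishes on $\mf h^\theta$, and Lemma~\ref{lem:sl2} gives $\psi_n(B_o)=\ii\kappa_oq_o^{-1/2}[m_n]_{q_o}$ with $m_n\in\Z$. Reducing modulo $h$ we get $m_n=nm_1$, and $m_1\ne0$ as $\psi$ is nontrivial. We conclude again by \eqref{eq:chi}.
\end{proof}

\begin{Lem}\label{lem:sym}
The traces of $\sK^x$ and $\sK^{-x}$ in the adjoint representation are equal.
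\end{Lem}

\begin{proof}
In S-type let $\phi=\Ad t$, where $t^{\alpha_o}=-1$ and $t^{\alpha_i}=1$ for $i\neq o$. In C-type let $\phi=(\Ad t)\circ\tau_\theta$, where $t^{\alpha_i}=1$ for $i\in X$ and $t^{\alpha_i+\alpha_{\tau_\theta(i)}}=z_i/z_{\tau_\theta(i)}$ for $i\notin X$. In both cases $\phi$ is a Hopf algebra automorphism fixing $\sR$, and the formula for $B_i$ shows that $\phi(B^x)=B^{-x}$. Hence $(\phi\otimes\phi)(\sE^x)$ is a ribbon braid for $B^{-x}$, and $\phi(\sK^x)\in\sK^{-x}Z(U)$ by Theorem~\ref{thm:formal}. The adjoint representation is trivial on $Z(U)$ and its class is fixed by $\phi$.
\end{proof}

\subsection{Traces of $K$-matrices}
For a representation $V$ of $U$, put
\[
T_V(y)=\Tr_V\bigl(\exp(-hC^{\mf k}-\pi\ii yZ)\,k\bigr),
\]
and let $T_V^{(0)}$ be the same function at $h=0$.

\begin{Lem}\label{lem:der}
For every $a\in\R$ there is $V$ such that $(T^{(0)}_V)'(a)\neq0$.
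\end{Lem}

\begin{proof}
Choose a maximal torus of $G$ whose Lie algebra contains $Z$. It contains $g=e^{-\pi\ii aZ}k$. A Weyl group element fixing $g$ fixes its unitary part $k$, so it is represented in $K$ and fixes $Z$. Take a regular function on the torus whose derivative along $Z$ at $g$ is $1$ and whose differential vanishes at the other points of the Weyl orbit of $g$. Its sum over the Weyl group is a linear combination of characters with nonzero derivative along $Z$ at $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By \eqref{eq:chi}, in a representation $V$ we have $\sK^x=\sum_ja_je^{r_jx}$, a finite sum with distinct $r_j\in\R$ and with Laurent series $a_j$ independent of $x$. This has no negative powers of $h$ for any $x\in\R$, so the $a_j$ are power series. Thus $\sK^x$ modulo $h$ depends only on $x^{(0)}$, and continuously so. It equals $e^{-\pi\ii x^{(0)}Z_x}k_x$. Hence the element $e^{-\pi Z_x}k_x$ of the finite group $Z(U)$ is independent of $x$, and all pairs $(k_x,Z_x)$ are conjugate. Theorem~\ref{thm:formal} therefore gives
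\begin{equation}\label{eq:tr1}
\Tr_V(\sK^x)=T_V(y(x)).
\end{equation}

Define $b'\in\R$ by $(d\psi\otimes\id)(2t^{\mf k})=\pi\ii b'Z$. Apply $\psi^n$ to the first leg in Theorem~\ref{thm:formal}(3) for $x=0$. By Lemma~\ref{lem:char} we get $\Tr_V(\sK^{nbh})=T_V(y_0+nb'h)$. So, with $\lambda=b'/b$, the identity
\begin{equation}\label{eq:tr2}
\Tr_V(\sK^x)=T_V(y_0+\lambda x)
\end{equation}
holds for all $x\in\Z bh$. Both sides are finite linear combinations of functions $e^{rx}$, and the series $e^{rbh}$ are distinct for distinct $r$. By the Vandermonde determinant the coefficients agree, so \eqref{eq:tr2} holds for all $x\in\R\fps$.

Comparing \eqref{eq:tr1} and \eqref{eq:tr2} modulo $h$, we find $T_V^{(0)}(x)=T_V^{(0)}(\lambda x)$ for real $x$. Lemma~\ref{lem:der} with $a=0$ gives $\lambda=1$. For general $x$, the series $y(x)$ and $y_0+x$ have the same constant term $a$ and the same image under every $T_V$. For $V$ as in Lemma~\ref{lem:der}, the difference of the images is $y(x)-y_0-x$ times a unit. Hence $y(x)=y_0+x$.

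Finally, $C^{\mf k}$ acts on $\mf m^\C$ by a scalar $c$, so
\[
T_{\mathrm{ad}}(y)=\Tr_{\mf k^\C}(q^{-C^{\mf k}})-q^{-c}\dim\mf m\,\cosh(\pi y).
\]
Lemma~\ref{lem:sym} gives $\cosh\pi(y_0+x)=\cosh\pi(y_0-x)$ for all $x$, whence $y_0=0$.
\end{proof}

\section{Comparison theorem for real $q$}\label{sec:real}

From now on $x$ is a fixed real number, and we write $B_h$, $K$, $k$, $\sK$, $\sE$ for $B^x$, $K_x$, $k_x$, $\sK^x$, $\sE^x$. We put $B_0=U(\mf k^\C)$. A map from $\R$ into a product of finite dimensional spaces is called \emph{analytic} if each component is real analytic.

\subsection{Orbits of compact groups}

\begin{Prop}\label{prop:orbit}
Let a compact group $\Gamma$ act linearly and continuously on finite dimensional real vector spaces $E_j$, and let $a,b\colon\R\to\prod_jE_j$ be analytic. Assume that for every $n$ there is a map $g_n\colon\R\to\Gamma$ such that each component of $g_n(h)a(h)-b(h)$ is $O(h^n)$ as $h\to0$. Then $b(h)\in\Gamma a(h)$ for every $h\in\R$.
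\end{Prop}

\begin{proof}
Let $J$ be a finite set of indices and $p$ an invariant polynomial on $E_J=\prod_{j\in J}E_j$. The analytic function $p(a(h))-p(b(h))$ vanishes to infinite order at $0$, so it is zero. Invariant polynomials separate the orbits in $E_J$: approximate a function equal to $0$ on one orbit and to $1$ on another by a polynomial, and average over $\Gamma$. Hence, for fixed $h$, the closed set of $g\in\Gamma$ such that $ga(h)$ and $b(h)$ agree in $E_J$ is nonempty. These sets decrease as $J$ grows, so they have a common point.
\end{proof}

To apply this we have to present the categories $\mc C_q(\theta,x)$ by an analytic family of data.

\subsection{Spherical vectors}
There are $*$-homomorphisms $\pi_h\colon U_q(\mf g)\to\mc U(G)$ that preserve the weight spaces, commute with $\tau$, and are such that $\pi_h(E_i)$ and $\pi_h(F_i)$ are analytic on $\R$ and equal the Chevalley generators at $h=0$. Indeed, in the canonical basis of an irreducible module the generators and the Gram matrix $S_h$ of the normalized invariant scalar product are analytic, and $S_h$ is positive definite for all $h$. It remains to conjugate by $S_0^{-1/2}S_h^{1/2}$. We use $\pi_h$ to let all the algebras $B_h$ act on the same Hilbert spaces. Their images are generated by $\mf h^\theta$, by $E_i$, $F_i$ ($i\in X$) and by $B_i$ ($i\notin X$), all of which are analytic.

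\begin{Lem}\label{lem:const}
A nonzero $B_h$-invariant vector in $V(-\lambda)$ has nonzero component along $\eta_\lambda$. For all representations $V$ and $V'$, the dimension of $\Hom_{B_h}(V,V')$ is independent of $h\in\R$.
\end{Lem}

\begin{proof}
Let $v\neq0$ be invariant, and let $v_\beta$ be a nonzero weight component of minimal height. For $i\notin X$, the component of $B_iv$ of weight $\beta-\alpha_i$ is $F_iv_\beta$. Hence $F_iv_\beta=0$, and the same is clear for $i\in X$. This proves the first claim, and shows that the invariant vectors form a space of dimension at most one.

By Frobenius reciprocity it remains to show that for $h\ne0$ such a $v$ exists exactly when \eqref{eq:sph} holds. Suppose it exists. The first claim gives $\lambda|_{\mf h^\theta}=0$. For $i\in I_{\mathrm{ns}}$, the projection of $v$ to the $U_{q_i}(\mf{sl}_2)$-module generated by $\eta_\lambda$ is nonzero and killed by $B_i$. In the notation of Lemma~\ref{lem:sl2} we have $B_i=b_a-\epsilon(b_a)$ for some real $a$. Since $a\mapsto[a]$ is injective on $\R$, the number $(\lambda,\alpha_i^\vee)$ is even.

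Conversely, the invariant vectors form the kernel of an analytic matrix. If \eqref{eq:sph} holds, its Taylor series at $0$ has a nonzero kernel. So its maximal minors vanish identically, and the kernel is nonzero for every $h$.
\end{proof}

\subsection{Analytic families}
We use three facts of perturbation theory \cite[Chapter~II]{Ka}. The orthogonal projection onto the kernel of an analytic matrix of constant rank is analytic. For an analytic family of orthogonal projections $P_h$, the solution of $W_h'=[P_h',P_h]W_h$, $W_0=1$, is an analytic family of unitaries with $W_hP_0W_h^*=P_h$; we call it the \emph{transport}. Finally, by Rellich's theorem, an analytic self-adjoint matrix can be written as $\sum_j\lambda_j(h)e_j(h)$, with distinct analytic functions $\lambda_j$ and analytic mutually orthogonal projections $e_j$.

\begin{Prop}\label{prop:family}
There are $*$-homomorphisms $\pi^B_h\colon B_h\to\mc U(K)$ with dense image, analytic on the generators and standard at $h=0$, which identify the representation category of $K$ with $\mc C_q(\theta,x)$. There are also analytic counital unitaries $\mc F_h$ and $\mc G_h$, equal to $1$ at $h=0$, such that $\mc F_h$ is $\tau$-invariant and
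\[
(\pi_h\otimes\pi_h)\Delta=(\Ad\mc F_h)\Delta\pi_h,\qquad(\pi^B_h\otimes\pi_h)\Delta=(\Ad\mc G_h)\Delta\pi_h^B .
\]
\end{Prop}

\begin{proof}
By Lemma~\ref{lem:const}, the Hilbert--Schmidt projections $P_h$ onto the spaces $\Hom_{B_h}(V,V')$ are analytic. This includes the case where $V'$ is a tensor product.

Realize each irreducible representation $Y$ of $K$ as $pV$ with $p\in\End_K(V)$ a projection, taking $V$ trivial if $Y$ is. Apply Rellich's theorem to $P_h(p)$. The projections $e_j(h)$ lie in $\End_{B_h}(V)$ outside a discrete set of $h$, hence for all $h$. So $p_h=\sum_{\lambda_j(0)=1}e_j(h)$ is an analytic projection in $\End_{B_h}(V)$ with $p_0=p$. Identifying $p_hV$ with $Y$ by transport, we get an analytic family of $*$-representations $Y_h$ of $B_h$ on $Y$.

The space $\Hom_{B_h}(Y'_h,Y_h\otimes V'')$ is the range of the analytic projection $S\mapsto(p_h\otimes1)P_h(S)p_h'$, so its dimension is constant. Taking $V''$ trivial, we see that the $Y_h$ are irreducible and pairwise inequivalent. Taking $Y$ trivial, we see that they exhaust the simple objects. Let $\pi_h^B$ be their product.

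Transport gives unitary maps $W_h\colon\Hom_K(Y',Y\otimes V'')\to\Hom_{B_h}(Y_h',Y_h\otimes V'')$. By Schur's lemma there is a unique unitary $\mc G_h$ on $Y\otimes V''$ with $\mc G_hS=W_h(S)$ for all $Y'$ and $S$. It has the required properties. We define $\mc F_h$ in the same way. It is $\tau$-invariant because the transport is canonically determined by the projections.
\end{proof}

Putting $u_h=(\epsilon\otimes\id)(\mc G_h)^*$, we get $\pi^B_h=(\Ad u_h)\pi_h$. The Taylor series of $\pi_h$ and $u_h$ at $0$ thus satisfy the assumptions of Theorem~\ref{thm:formal}; density holds because it holds modulo $h$. By Theorem~\ref{thm:A}, the KZ-parameter is the constant $x$.

\begin{Lem}\label{lem:Kan}
The matrices $\pi_h(\sK)^{\pm1}$ are analytic on $\R$.
\end{Lem}

\begin{proof}
By construction their entries are meromorphic near $\R$. By Theorem~\ref{thm:formal}(3), the expansions at $0$ of their squared Hilbert--Schmidt norms in $V$ are those of the entire functions $\Tr_V\exp(\mp2(hC^{\mf k}+\pi\ii xZ))$. The squared norms are therefore equal to these functions, and there are no real poles.
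\end{proof}

So the formulas for $\sE$ can be specialized at every real $h$. The identities required of a ribbon braid, including naturality in the first leg, hold for Taylor series and hence for all $h$. In the block $Y\otimes V''$, the element $(\pi^B_h\otimes\pi_h)(\sE)$ is the compression of $\sR_{21}(1\otimes\sK)\sR^\tau$ by $p_h\otimes1$, so it is analytic.

\subsection{Proof of the comparison theorem}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Transport the structure of $\mc C_q(\theta,x)$ by $\pi_h$ and $\pi_h^B$, and twist it by $(\mc F_h^*,\mc G_h^*)$. We get an analytic family $b(h)=(\Phi_h,\mc R_h,\Psi_h,\mc E_h)$, with undeformed coproduct and coaction and with automorphism $\tau$. Let $a(h)$ be the KZ-data with parameter $x$.

Let $\Gamma$ be the group of pairs of counital unitaries $(\mc F,\mc G)$ such that $\mc F\in\mc U(G^2)$ is invariant under $U$ and $\tau$, and $\mc G\in\mc U(K\times G)$ is invariant under $K$. It is a closed subgroup of a product of unitary groups, hence compact. By invariance, \eqref{eq:twist} defines a continuous linear action of $\Gamma$ on every block of
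\[
\mc U(G^3)\times\mc U(G^2)\times\mc U(K\times G^2)\times\mc U(K\times G).
\]

Compose the twist of Theorem~\ref{thm:formal} with the Taylor series of $(\mc F_h^*,\mc G_h^*)$. We obtain formal unitaries $(\mc F,\mc G,v)$ carrying the Taylor series of $a$ to that of $b$, with the extra factor $1\otimes v^{-1}$ in the braid. Since the coproducts, coactions and automorphisms are the same on both sides, $\mc F$ is $U$-invariant, $\mc G$ is $K$-invariant and $v$ is central. Put $c=v^{-1/2}$, so that $\tau(c)=c^{-1}$, and replace $(\mc F,\mc G)$ by
\[
\bigl((c\otimes c)\mc F\Delta(c)^{-1},\ (1\otimes c)\mc G\bigr).
\]
This does not affect the twisted associators and $R$-matrix. It absorbs the factor $1\otimes v^{-1}$, and by Theorem~\ref{thm:formal}(2) it makes $\mc F$ invariant under $\tau$.

The coefficients of $\log\mc F$ and $\log\mc G$ are skew-adjoint, invariant, and killed by the relevant counits. Truncating the logarithms at order $n$ and exponentiating, we get maps $g_n\colon\R\to\Gamma$ with $g_n(h)a(h)-b(h)=O(h^n)$ in every block. By Proposition~\ref{prop:orbit}, $b(h)$ is a unitary twist of $a(h)$ for every real $h$.
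\end{proof}

As in \cite[Section~5.4]{DNTY23}, an equivalence of module categories yields a Kohno--Drinfeld theorem. It now covers the Hermitian case and all simple objects.

\begin{Cor}
Let $q>0$, $q\ne1$, let $Y$ be an irreducible representation of $K$, and let $V$ be a representation of $U\rtimes\langle\tau\rangle$. The representations of the type $\mathrm B_n$ braid group on $Y_h\otimes V^{\otimes n}$ defined by $\sE$ and $\sR$, and on $Y\otimes V^{\otimes n}$ defined by the cyclotomic KZ-equations with parameter $x$, are unitarily equivalent.
\end{Cor}

We record another consequence. The operator $\sK\tau$ is unitarily conjugate to the product of $k\tau$ and a positive operator commuting with it. Hence
\begin{equation}\label{eq:star}
\sK^*=\tau(\sK)\zeta^{-1},\qquad\text{where}\quad\zeta=(k\tau)^2\in Z(U).
\end{equation}

\section{Comparison with the Vogan picture}\label{sec:vogan}

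Throughout this section $0<q<1$. For a weight $\omega$ we put $\bar\omega=\frac12(\omega+\tau\omega)$, and we identify it with the restriction of $\omega$ to $\mf h^\tau$. We write $\bar Q_+$ for the image of $Q_+$.

\subsection{Twisted doubles}\label{ssec:double}
We recall the third construction of \cite[Section~3]{DNTY19}. Following \cite[Section~2]{DCM}, we work with the part of the double generated by the coefficients of the braid.

The twisted double is the space $U_q(\mf b^-)\otimes U_q(\mf b^+)$ with the interchange relation $L_1^-\sR_{12}L_2^+=L_2^+\sR_{12}^\tau L_1^-$. Here $L^-=\sR_{21}$ and $L^+=\sR^\tau$ have their first legs in the respective Borel subalgebras. The coproducts define a coaction $\alpha$ of $U_q(\mf g)$. The matrix $\bZ=L^-L^+$ satisfies
\begin{equation}\label{eq:Z}
(\alpha\otimes\id)(\bZ)=\sR_{21}\bZ_{02}\sR^\tau_{12},\qquad
(\id\otimes\Delta)(\bZ)=\sR_{12}^{-1}\bZ_{02}\sR^\tau_{12}\bZ_{01},
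\end{equation}
and $\bZ(1\otimes q^{-C})$ is a ribbon $\tau$-braid. Separating the Cartan parts, we can write
\begin{equation}\label{eq:gauss}
\bZ=\mathbf N\,\mathbf A\,(\id\otimes\tau)(\mathbf N^*),\qquad\mathbf N=\tilde\sR_{21},
\end{equation}
where $\mathbf A$ equals $q^{(\omega,\omega-\tau\omega)/2}A_{-\omega}\otimes1$ on the vectors of weight $\omega$ in the second leg, and $A_\omega A_{\omega'}=A_{\omega+\omega'}$.

Let $\mc D$ be the subalgebra generated by the elements $F_i$, $F_i^*=K_i^{-1}E_i$ and $A_\omega$. As a vector space it is the tensor product of $U_q(\mf n^-)$, the group algebra of $P$, and $U_q(\mf n^-)^*$. We have
\begin{gather}
A_\omega F_i=q^{-2(\omega,\bar\alpha_i)}F_iA_\omega,\qquad A_\omega F_i^*=q^{2(\omega,\bar\alpha_i)}F_i^*A_\omega,\notag\\
F_i^*F_j-q^{(\alpha_i,\alpha_j)}F_jF_i^*=\frac{\delta_{ij}-\delta_{\tau(i),j}\,q^{-(\alpha_j,\alpha_j-\tau\alpha_j)/2}A_{-\alpha_j}}{q_i-q_i^{-1}},\label{eq:rel}
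\end{gather}
as well as $\alpha(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i$ and $\alpha(A_\omega)=A_\omega\otimes K_{\omega+\tau\omega}$.

Let $\nu=(\Ad t)\circ\tau$, $t\in T$, be an involution. A vector $\xi$ in a $\mc D$-module has \emph{weight} $\lambda$, a real $\tau$-fixed weight, if
\[
A_\omega\xi=t^{-\omega}q^{2(\lambda,\omega)}\xi\qquad(\omega\in P).
\]
So it is the elements $t^\omega A_\omega$ that act positively, and when \eqref{eq:rel} is written in terms of them, the signs $t^{\alpha_j}$ of the Vogan diagram appear. A \emph{unitary $t$-module} is a $\mc D$-module with a scalar product which is an orthogonal direct sum of weight spaces and in which $F_i^*$ is adjoint to $F_i$. A \emph{vacuum vector} is a nonzero weight vector killed by all $F_i$.

There is a unique irreducible module $M(\lambda)$ generated by a vacuum vector of weight $\lambda$. A unitary module generated by a vacuum vector is irreducible, since a proper submodule is orthogonal to that vector. The category \emph{generated} by a unitary module $M$ consists of the direct summands of the modules $M\otimes V$, with $V$ an admissible representation of $U_q(\mf g)$.

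\begin{Lem}\label{lem:univ}
The matrix entries of $\bZ$ span an algebra $\mc Z$, which is universal for the second relation in \eqref{eq:Z} together with $(\id\otimes\epsilon)(\bZ)=1$. It contains the elements $a_i=A_{\varpi_i}$, and $\mc D$ is its localization at these elements.
\end{Lem}

\begin{proof}
This is essentially contained in \cite{DCM}. The matrix $\sR^\tau$ is triangular and remains invertible after transposing one leg. So \eqref{eq:Z} expresses products of entries linearly in terms of entries, and for universality it suffices to see that $f\mapsto(\id\otimes f)(\bZ)$ is injective on matrix coefficients $f$. We have $\mathbf N=\sum_rf_r\otimes e_r$ for bases $(f_r)$ and $(e_r)$ of $U_q(\mf n^-)$ and $U_q(\mf n^+)$. If $(\id\otimes f)(\bZ)=0$, the triangular decomposition of $\mc D$ gives $f(e_rp_\omega\tau(e_{r'})^*)=0$ for all $r$, $r'$ and all weight projections $p_\omega$. Hence $f=0$.

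By \eqref{eq:gauss}, the entries $\langle\eta_\varpi,\bZ\eta_\varpi\rangle$, $\langle E_i\eta_\rho,\bZ\eta_\rho\rangle$ and $\langle\eta_\rho,\bZ E_{\tau(i)}\eta_\rho\rangle$ are nonzero multiples of $A_\varpi$, $F_iA_\rho$ and $A_\rho F_i^*$. The $a_i$ commute up to positive scalars with all entries taken in weight bases. The last claim follows.
\end{proof}

\subsection{Generation by the $K$-matrix}
We return to the coideal $B=B_h$. Writing $V^\tau$ for $V$ with the action twisted by $\tau$, we have $\sK_V\in\Hom_B(V^\tau,V)$.

\begin{Prop}\label{prop:gen}
Every $B$-intertwiner between admissible $U_q(\mf g)$-modules is obtained from $U_q(\mf g)$-intertwiners and the operators $\sK_V$ by linear combinations, compositions, adjoints and the operations $S\mapsto S\otimes1$.
\end{Prop}

\begin{proof}
Call the morphisms so obtained \emph{generated}. Let $\Sigma$ be the set of $\lambda\in P_+$ satisfying \eqref{eq:sph}. For $\lambda\in\Sigma$, let $v_\lambda\in V(-\lambda)$ be the invariant vector with lowest component $\eta_\lambda$, viewed as a morphism $\C\to V(-\lambda)$. By Frobenius reciprocity it suffices to show that every $v_\lambda$ is generated.

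We first treat $\lambda=(1-\Theta)\varpi$ with $\varpi\in P_+$. Grade all modules by the linear functional $\ell$ that is $0$ on $\alpha_i$ for $i\in X$ and $1$ on the other simple roots. By \eqref{eq:K}, $\sK^0$ maps $V_{\le d}$ into $V_{\ge-d}$. The second leg of $\sR^\tau$ does not raise the degree and that of $\sR_{21}$ does not lower it. So the second leg of $\sE^0$, and hence $\sK$, has the same property. As $\sK$ is invertible and the two spaces have equal dimension, $\sK$ induces isomorphisms $V_d\to V_{-d}$.

Take $V=V(-\varpi)$ and view $\sK_V$ as a generated invariant vector in $V\otimes(V^\tau)^*$. This module has lowest weight $-\varpi-\tau_\theta\varpi$, and we have just seen that the vector has a nonzero component in the lowest degree $-2\ell(\varpi)$. So it projects nontrivially to a summand $V(-\lambda)$ such that $\varpi+\tau_\theta\varpi-\lambda$ is a sum of roots $\alpha_i$ with $i\in X$. Then $\lambda\in\Sigma$ and $v_\lambda$ is generated. Since $\Theta\lambda=-\lambda$, and $1-\Theta$ kills these roots and satisfies $(1-\Theta)\tau_\theta=1-\Theta$, we get
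\[
\lambda=\tfrac12(1-\Theta)(\varpi+\tau_\theta\varpi)=(1-\Theta)\varpi .
\]

Now let $\lambda\in\Sigma$ be arbitrary. The classical $U^\theta$-invariant vector has a nonzero lowest component, so $\lambda$ is trivial on $T^\theta$. This means that $\lambda\in(1-\Theta)P$. Hence $\lambda+\lambda'=\lambda''$ for some $\lambda',\lambda''\in(1-\Theta)P_+$. Let $j\colon V(-\lambda'')\to V(-\lambda')\otimes V(-\lambda)$ be the intertwiner with $j\eta_{\lambda''}=\eta_{\lambda'}\otimes\eta_\lambda$. The vector $v_{\lambda'}\otimes v_\lambda$ is $B$-invariant, and comparing lowest components we get $j^*(v_{\lambda'}\otimes v_\lambda)=v_{\lambda''}$. The generated vector $(v_{\lambda'}^*\otimes1)jv_{\lambda''}$ thus has scalar product $\|v_{\lambda''}\|^2\neq0$ with $v_\lambda$. So it is a nonzero multiple of $v_\lambda$.
\end{proof}

Let $\mathbf U_V\in\mc O_q(U)\otimes\End(V)$ be the unitary matrices of coefficients. For $S\colon V\to V'$, put $\hat S=\mathbf U_{V'}(1\otimes S)\mathbf U_V^*$. This operation preserves compositions and adjoints, fixes $U_q(\mf g)$-intertwiners, and satisfies $\widehat{S\otimes1}=\hat S\otimes1$. In particular, it commutes with right partial traces.

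Let $\mc A\subset\mc O_q(U)$ be the algebra generated by the entries of the matrices $\hat\sK_V$. It is a $*$-algebra by \eqref{eq:star}. By Proposition~\ref{prop:gen}, $\hat S$ has entries in $\mc A$ for every $B$-intertwiner $S$.

\begin{Rem}
It follows that $\mc A$ is the entire quantized function algebra of $U/K$. In \cite{DCM} the corresponding statement is proved outside the types EIII, EIV, EVI, EVII and EIX.
\end{Rem}

The identity $\Delta(\sK)=\sR_{21}\sK_2\sR^\tau\sK_1$ involves only braidings and tensoring on the right, so it passes to $\hat\sK$. By Lemma~\ref{lem:univ} we get a surjective homomorphism
\[
\mc Z\to\mc A,\qquad\bZ\mapsto\hat\sK(1\otimes q^C).
\]
We keep the notation $a_i$ for the images of the $a_i$. By \eqref{eq:star} we have $\bZ^*=(\id\otimes\tau)(\bZ)(1\otimes\zeta^{-1})$ over $\mc A$. In view of \eqref{eq:gauss}, this gives $a_i^*=\zeta^{\varpi_i}a_{\tau(i)}$. It also shows that $F_i^*$ is adjoint to $F_i$ in every $*$-representation of $\mc A$ in which the $a_i$ are invertible.

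\begin{Lem}\label{lem:functor}
Let $M\ne0$ be a $*$-representation of $\mc A$ that is a unitary $t$-module. Then $V\mapsto M\otimes V$, $S\mapsto\hat S$ extends to a faithful module $*$-functor $Y\mapsto M_Y$ from $\mc C_q(\theta,x)$ to unitary $t$-modules, and this functor preserves the ribbon braids.

If $Y$ is simple and $M_Y$ has a vacuum vector of weight $\rho+f$, then for every irreducible $V$ with $\tau$-fixed lowest weight we have
\begin{equation}\label{eq:HC}
(\id\otimes\Tr_q)\bigl((\sE_{Y,V}\,q^C\tau)^{-1}\bigr)=\Tr_V\bigl((tK_{-2f}\tau)^{-1}\bigr).
\end{equation}
\end{Lem}

\begin{proof}
By the first relation in \eqref{eq:Z}, the matrix $\bZ$ of the module $M\otimes V$ is $\hat\sE_{V,V'}q^C$. By naturality of $\sE$, the operators $\hat S$ commute with $\mc Z$, hence with $\mc D$. This gives the functor, with $M_Y=\hat p(M\otimes V)$ for $Y=pV$. It is faithful because the partial trace of $\hat S^*\hat S$ is $\Tr_q(S^*S)$.

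The left hand side of \eqref{eq:HC} is a scalar, which we can compute on a unit vacuum vector $\xi\in M_Y$. By \eqref{eq:gauss}, the compressions of $\bZ^{-1}$ and $\mathbf A^{-1}$ to $\xi\otimes V$ coincide. Only the $\tau$-fixed weights $\omega$ contribute to the trace, and on these $K_{-2\rho}\mathbf A^{-1}$ acts by $t^{-\omega}q^{2(f,\omega)}$.
\end{proof}

\subsection{Existence of unitary modules}
The material of this subsection is close to \cite{DC}. We give direct proofs, valid for all $x$.

The operators $\hat\sK_V\hat\sK_V^*$ satisfy polynomial equations, so $\mc A$ has an enveloping C$^*$-algebra. In it the $a_i$ are commuting normal elements. Call $t\in T$ a \emph{phase} if their joint spectrum contains a point of $\prod_it^{-\varpi_i}\R_{>0}$. The formula for $a_i^*$ shows that then $(t\tau)^2=\zeta$.

\begin{Lem}\label{lem:exist}
Phases exist. For every phase $t$ there is a $*$-representation of $\mc A$ that is a unitary $t$-module generated by a vacuum vector.
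\end{Lem}

\begin{proof}
Let $V=V(-\rho)$. Up to a scalar, $\prod_ia_i\in\mc O_q(U)$ is the matrix coefficient of $V\otimes(V^\tau)^*$ between the vector $\sK_V\neq0$ and the tensor product of a lowest and a highest weight vector. The latter vector is cyclic. Hence $\prod_ia_i\ne0$, and a phase exists.

Given a phase $t$, extend the corresponding character of $C^*(1,a_i)$ to a state, and let $\xi_0$ be its GNS-vector. It is a joint eigenvector of the $a_i$, so $\mc A\xi_0$ is a unitary $t$-module. Each $F_j$ multiplies the eigenvalues of the bounded operator $\prod_ia_i$ by $q_j^{-2}>1$. So by applying the $F_j$ to $\xi_0$ we eventually reach a vacuum vector, and we take the submodule it generates.
\end{proof}

\begin{Prop}\label{prop:phase}
An element $t\in T$ is a phase if and only if $t\tau$ is $U$-conjugate to $k\tau$.
\end{Prop}

\begin{proof}
For each $q\in(0,1)$ choose any phase $t_q$ and a module as in Lemma~\ref{lem:exist}. Let $g_q=t_qK_{-2f}\tau\in G\tau$ be the element in \eqref{eq:HC} for $Y=\un$, and put $g_1=e^{-\pi\ii xZ}k\tau$. By \eqref{eq:HC} and Lemma~\ref{lem:Kan}, the numbers $\Tr_V(g_q^{-1})$ are continuous in $q\in(0,1]$. By the Peter--Weyl theorem, the functions $g\mapsto\Tr_V(g^{-1})$ span the conjugation invariant regular functions on $G\tau$. So the characteristic polynomial of $g_q$ in any representation of $U\rtimes\langle\tau\rangle$ is continuous in $q$.

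Now $g_q$ is the product of $t_q\tau$ and a commuting positive element, and $(t_q\tau)^2=\zeta$. The arguments of its eigenvalues therefore lie in a fixed finite set, so they do not depend on $q$. Thus all characters agree on $t_q\tau$ and $k\tau$, and these elements are conjugate. This proves one implication.

For the converse we show that the set of $t\tau$, with $t$ a phase, is closed under $U$-conjugacy inside $T\tau$. It is closed under conjugation by $s\in T$, since translation by $s$ is an automorphism of $\mc A$ with $\bZ\mapsto s\bZ\tau(s)^{-1}$. The algebra $\mf t^\tau$ is a Cartan subalgebra of the centralizer of any element of $T\tau$, and its own centralizer is $T$. Hence two conjugate elements of $T\tau$ are conjugate by a representative of an element of $W^\tau$. The group $W^\tau$ is generated by the longest elements $w_O$ attached to the $\tau$-orbits $O\subset I$.

Let $t$ be a phase. If $|O|=2$, the fixed points of $\Ad(t\tau)$ in the semisimple subalgebra attached to $O$ form a copy of $\mf{su}_2$, whose Weyl group element represents $w_O$. So $w_O$ has a representative commuting with $t\tau$. The same is true if $O=\{i\}$ and $t^{\alpha_i}=1$. In the remaining case $O=\{i\}$ and $t^{\alpha_i}=-1$, the reflection $s_i$ changes the sign of $t^{\varpi_i}$ and fixes the other $t^{\varpi_j}$. We have to show that this gives a phase.

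Take $M$ as in Lemma~\ref{lem:exist}, with unit vacuum vector $\xi$. The coproduct of $\mc O_q(U)$, followed by restriction to the $i$-th copy of $U_{q_i}(\mf{sl}_2)$ in the first leg, gives a $*$-homomorphism
\[
\delta\colon\mc A\to\mc O_{q_i}(\mathrm{SU}(2))\otimes\mc A .
\]
Let $\varphi$ be its composition with the product of the Haar state and the vector state of $\xi$. For $j\neq i$ we have $\delta(a_j)=1\otimes a_j$, so the distribution of $a_j$ under $\varphi$ is concentrated at its eigenvalue on $\xi$.

To find the distribution of $a_i$, let $V_n$ be the $U_{q_i}(\mf{sl}_2)$-module of dimension $n+1$ generated by $\eta_{n\varpi_i}$, and let $\bZ_n$ be the compression of $\bZ$ to it. The orthogonality relations give
\[
\varphi(a_i^n)=[n+1]_{q_i}^{-1}\,\langle\xi,(\id\otimes\Tr_{q_i})(\bZ_n)\xi\rangle .
\]
On $M_i=\C[F_i^*]\xi$ the operator $A_{\alpha_i}$ is negative; put $K'=\ii(-A_{\alpha_i})^{1/2}$. By \eqref{eq:rel}, the operators $K'F_i^*$, $F_i$, $K'$ make $M_i$ a lowest weight $U_{q_i}(\mf{sl}_2)$-module, and $c=a_iK'^{-1}$ is a scalar on it. Since $V_n$ is killed by $F_j$ for $j\ne i$, formula \eqref{eq:gauss} shows that $\bZ_n=c^n\sR_{21}\sR$ on $M_i\otimes V_n$, with the $R$-matrix of $U_{q_i}(\mf{sl}_2)$. The partial trace of $\sR_{21}\sR$ is the standard central element that acts on a lowest weight vector as $\sum_{l=0}^n(q_i^{-1}K')^{n-2l}$. Let $r_1$ and $r_2$ be the eigenvalues of $q_i^{-1}a_i$ and $q_ia_iA_{\alpha_i}^{-1}$ on $\xi$. Then $r_2/r_1<0$ and
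\[
\varphi(a_i^n)=\frac{r_1^{n+1}-r_2^{n+1}}{(r_1-r_2)[n+1]_{q_i}}
=(q_i^{-1}-q_i)\sum_{m\ge0}\frac{(r_1q_i^{2m+1})^{n+1}-(r_2q_i^{2m+1})^{n+1}}{r_1-r_2}.
\]
As $t^{\varpi_i}a_i$ is self-adjoint, the moments determine the distribution, and it has an atom at $r_2q_i\in-t^{-\varpi_i}\R_{>0}$. Thus $s_i(t)$ is a phase.
\end{proof}

\subsection{Lowest weights}
Let $\nu=(\Ad t)\circ\tau$, $Z$ and $x$ be as in Theorem~\ref{thm:C}, and let $\theta$ be a Satake form that is $U$-conjugate to $\nu$. Only the product $xZ$ enters the KZ-data, and $t$ may be changed by an element of $Z(U)$. So we may assume that $(t\tau,Z)$ is conjugate to $(k_x\tau,Z_x)$. By Proposition~\ref{prop:phase}, $t$ is a phase. Let $M$ be a module as in Lemma~\ref{lem:exist}. Theorem~\ref{thm:B} and Lemma~\ref{lem:functor} give a faithful braided module $*$-functor $Y\mapsto M_Y$ on $\mc C_\KZ(\nu,x)$, with $M_\un=M$. From now on $K=U^\nu$, with maximal torus $T^\tau$, and $k=t$ in \eqref{eq:EKZ}.

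\begin{Prop}\label{prop:weight}
Let $Y$ be an irreducible representation of $K$. If $M_Y$ has a vacuum vector of weight $\rho+f$, then $|f|=|\Lambda_Y|$ and $f-\Lambda_Y\in\bar Q_+$. Moreover, $M_Y$ has a vacuum vector of weight $\rho+\Lambda_Y$.
\end{Prop}

\begin{proof}
Call $(Y,f)$ a \emph{pair} if $M_Y$ has a vacuum vector $\xi$ of weight $\rho+f$. Take $\varpi\in P_+$ and $V=V(-\varpi)$. Then $\xi\otimes\eta_\varpi$ is a vacuum vector in $M_Y\otimes V$. By \eqref{eq:gauss} it is an eigenvector of the braid $\bZ(1\otimes q^{-C})$ and of its adjoint, and the eigenvalue of the braid is
\[
t^{-\varpi}q^{|f|^2-|f-\bar\varpi|^2}.
\]
On the other hand, $2t^{\mf k}_{01}+C_1^{\mf k}=\Delta(C^{\mf k})-C_0^{\mf k}$. So the positive factor in \eqref{eq:EKZ} acts on a simple summand $Y'\subset Y\otimes V$ by $q^{|\Lambda_Y|^2-|\Lambda_{Y'}|^2}$. Decompose $Y\otimes V$ into simple summands, compatibly with the eigenspaces of $t\tau$ on $V$ if $\tau\varpi=\varpi$. The vector $\xi\otimes\eta_\varpi$ has a nonzero projection to some $M_{Y'}$. We obtain a pair $(Y',f-\bar\varpi)$ such that $\gamma=\Lambda_{Y'}-\Lambda_Y$ has the following properties:
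\begin{enumerate}
\item[(a)] $\gamma$ is a $T^\tau$-weight of $V$;
\item[(b)] $|\Lambda_Y+\gamma|^2-|\Lambda_Y|^2=|f-\bar\varpi|^2-|f|^2$;
\item[(c)] if $\tau\varpi=\varpi$, then $t^{-\varpi}$ is an eigenvalue of $t\tau$ on the $\gamma$-weight space of $V$.
\end{enumerate}

Iterate this with $\varpi=\rho$. We get pairs $(Y_n,f-n\rho)$; put $\Lambda_n=\Lambda_{Y_n}$ and $\gamma_n=\Lambda_{n+1}-\Lambda_n$. By (b), the number $|\Lambda_n|^2-|f-n\rho|^2$ is independent of $n$. Hence $|\Lambda_n/n|\to|\rho|$ and $(\Lambda_n/n,\gamma_n)\to|\rho|^2$. As $|\gamma_n|\le|\rho|$, it follows that $\Lambda_n/n-\gamma_n\to0$. The $\gamma_n$ lie in a finite set and the increments of $\Lambda_n/n$ tend to zero, so $\gamma_n$ is eventually constant, of length $|\rho|$. A weight of $V(-\rho)$ whose restriction has this length is extremal and $\tau$-fixed. Thus $\Lambda_n=-nw\rho+O(1)$ for some $w\in W^\tau$.

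Now fix $\varpi\in P_+$ and apply the construction to $(Y_n,f-n\rho)$ and $\varpi$. For large $n$, the terms of order $n$ in (b) force $(-w\rho,\gamma)=(\rho,\varpi)$. The only weight of $V$ with this property is $-w\varpi$. So $\gamma=-w\bar\varpi$, and the $\gamma$-weight space is one-dimensional. Identity (b) becomes $(w^{-1}\Lambda_n,\varpi)=(f-n\rho,\varpi)$. Letting $\varpi$ run over the fundamental weights, we get $w^{-1}\Lambda_n=f-n\rho$ for large $n$.

We claim that $w=1$. For a representative $\dot w$, write $\dot w^{-1}t\tau\dot w=t'\tau$ with $t'\in T$. By (c), $t'$ and $t$ agree on all $\tau$-fixed weights. Hence $t'=st\tau(s)^{-1}$ for some $s\in T$, and $w$ has a representative in $K$. The weight $\rho$ is dominant for $K$, and so is $w\rho$, since the $\Lambda_n$ are antidominant. Therefore $w\rho=\rho$, proving the claim.

Thus $\Lambda_n=f-n\rho$ for large $n$. This gives $|\Lambda_Y|=|f|$. By (a) we have $\Lambda_n\in\Lambda_Y-n\rho+\bar Q_+$, so $f-\Lambda_Y=\bar\beta$ for some $\beta\in Q_+$.

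It remains to prove the last statement. The module $M_Y$ is nonzero and its weights are bounded below. So a pair $(Y,f)$ exists, and every weight of $M_Y$ lies in $\rho+f'+\bar Q_+$ for some pair $(Y,f')$. With $\beta$ as above, choose $m$ such that $\varpi=m\rho+\beta$ is dominant. For large $n$ the construction applied to $(Y_n,f-n\rho)$ and $\varpi$ gives a pair $(Y',\Lambda_{Y'})$ with
\[
\Lambda_{Y'}=f-n\rho-\bar\varpi=\Lambda_Y-(n+m)\rho .
\]
Such a $Y'$ occurs in $Y\otimes V(-(n+m)\rho)$, being generated by the product of the lowest weight vectors. Hence $\rho+\Lambda_{Y'}$ is a weight of $M_Y\otimes V(-(n+m)\rho)$, so $\Lambda_Y-f'\in\bar Q_+$ for some pair $(Y,f')$. We know that also $f'-\Lambda_Y\in\bar Q_+$. Therefore $f'=\Lambda_Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Since $M$ is irreducible, Proposition~\ref{prop:weight} gives $M=M(\rho+\Lambda_\un)$, and $\End_{\mc D}(M)=\C$. Let $Y$ be simple with $\Hom_{\mc D}(M,M_Y)\ne0$. Then $M_Y$ has vacuum vectors of weights $\rho+\Lambda_\un$ and $\rho+\Lambda_Y$. We claim that $Y$ is trivial.

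In the non-Hermitian case, the equality $|\Lambda_Y|=|\Lambda_\un|$ means that $C^{\mf k}$ vanishes on $Y$, which proves the claim. In the Hermitian case $\tau=\id$, and by \eqref{eq:HC} all characters of $G$ agree on $tK_{-2\Lambda_\un}$ and $tK_{-2\Lambda_Y}$. These elements are therefore conjugate by some $w\in W$. By uniqueness of the polar decomposition, $w$ fixes $t$ and $w\Lambda_\un=\Lambda_Y$. So $w$ belongs to the Weyl group of $K$. Both weights are antidominant for $K$, hence they are equal and $Y$ is trivial.

It follows that the map $\Hom_K(\un,V)\to\Hom_{\mc D}(M,M\otimes V)$ is bijective for every $V$. By Frobenius reciprocity the functor is fully faithful, so it is an equivalence onto the category generated by $M$. In particular, $\End_{\mc D}(M_Y)=\C$ for simple $Y$. The unitary module $M_Y$ has finite dimensional weight spaces, so the submodule generated by a vacuum vector of weight $\rho+\Lambda_Y$ is a direct summand. Hence $M_Y=M(\rho+\Lambda_Y)$.
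\end{proof}

\begin{Rem}\label{rem:ss}
An involution of a compact semisimple Lie algebra is a direct sum of involutions of the kind considered above, flips of two isomorphic simple factors, and identity maps. All three constructions respect this decomposition. Sections~\ref{sec:real} and~\ref{sec:vogan} use simplicity of $\mf u$ and nontriviality of $\theta$ only through the results quoted in Section~\ref{sec:prelim}. For flips, Theorem~\ref{thm:formal} holds by \cite[Remarks~4.18 and~5.7]{DNTY23}. For the identity map the coideal is $U_q(\mf g)$ itself, and the rigidity arguments of \cite[Section~2.2]{DNTY23} apply with $\mf m=0$. With these inputs, Theorems~\ref{thm:B} and~\ref{thm:C} carry over to semisimple $\mf u$, with one parameter $x$ for each Hermitian factor.
\end{Rem}

\begin{thebibliography}{DNTY23}

\bibitem[BK19]{BK} M. Balagovi\'c and S. Kolb, \emph{Universal K-matrix for quantum symmetric pairs}, J. Reine Angew. Math. \textbf{747} (2019), 299--353.

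\bibitem[BW18]{BW} H. Bao and W. Wang, \emph{A new approach to Kazhdan--Lusztig theory of type B via quantum symmetric pairs}, Ast\'erisque \textbf{402} (2018).

\bibitem[Bro12]{Br} A. Brochier, \emph{A Kohno--Drinfeld theorem for the monodromy of cyclotomic KZ connections}, Comm. Math. Phys. \textbf{311} (2012), 55--96.

\bibitem[DC20]{DC} K. De Commer, \emph{Invariant quantum measure on $q$-deformed twisted adjoint orbits}, arXiv:2001.11734.

\bibitem[DCM20]{DCM} K. De Commer and M. Matassa, \emph{Quantum flag manifolds, quantum symmetric spaces and their associated universal K-matrices}, Adv. Math. \textbf{366} (2020), 107029.

\bibitem[DNTY19]{DNTY19} K. De Commer, S. Neshveyev, L. Tuset and M. Yamashita, \emph{Ribbon braided module categories, quantum symmetric pairs and Knizhnik--Zamolodchikov equations}, Comm. Math. Phys. \textbf{367} (2019), 717--769.

\bibitem[DNTY23]{DNTY23} K. De Commer, S. Neshveyev, L. Tuset and M. Yamashita, \emph{Comparison of quantizations of symmetric spaces: cyclotomic Knizhnik--Zamolodchikov equations and Letzter--Kolb coideals}, Forum Math. Pi \textbf{11} (2023), e14; arXiv:2009.06018.

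\bibitem[Dri89]{Dr} V. G. Drinfeld, \emph{Quasi-Hopf algebras}, Algebra i Analiz \textbf{1} (1989), no.~6, 114--148.

\bibitem[Enr07]{En} B. Enriquez, \emph{Quasi-reflection algebras and cyclotomic associators}, Selecta Math. (N.S.) \textbf{13} (2007), 391--463.

\bibitem[EE05]{EE} B. Enriquez and P. Etingof, \emph{Quantization of classical dynamical $r$-matrices with nonabelian base}, Comm. Math. Phys. \textbf{254} (2005), 603--650.

\bibitem[Hos25]{Ho} M. Hoshino, \emph{Semisimple module categories with fusion rules of the compact flag manifold type}, arXiv:2510.12057.

\bibitem[Kat76]{Ka} T. Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.

\bibitem[KL94]{KL} D. Kazhdan and G. Lusztig, \emph{Tensor structures arising from affine Lie algebras. III, IV}, J. Amer. Math. Soc. \textbf{7} (1994), 335--381, 383--453.

\bibitem[Kol14]{Ko14} S. Kolb, \emph{Quantum symmetric Kac--Moody pairs}, Adv. Math. \textbf{267} (2014), 395--469.

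\bibitem[Kol20]{Ko20} S. Kolb, \emph{Braided module categories via quantum symmetric pairs}, Proc. Lond. Math. Soc. \textbf{121} (2020), 1--31.

\bibitem[Koo93]{Koo} T. H. Koornwinder, \emph{Askey--Wilson polynomials as zonal spherical functions on the $\mathrm{SU}(2)$ quantum group}, SIAM J. Math. Anal. \textbf{24} (1993), 795--813.

\bibitem[Let99]{Le99} G. Letzter, \emph{Symmetric pairs for quantized enveloping algebras}, J. Algebra \textbf{220} (1999), 729--767.

\bibitem[Let00]{Le00} G. Letzter, \emph{Harish-Chandra modules for quantum symmetric pairs}, Represent. Theory \textbf{4} (2000), 64--96.

\bibitem[Mee25]{Me} S. Meereboer, \emph{Based morphisms for characters of quantum symmetric pairs}, arXiv:2510.17655.

\bibitem[NT11]{NT} S. Neshveyev and L. Tuset, \emph{Notes on the Kazhdan--Lusztig theorem on equivalence of the Drinfeld category and the category of $U_q\mf g$-modules}, Algebr. Represent. Theory \textbf{14} (2011), 897--948.

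\end{thebibliography}

\end{document}
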